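\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Uniform affine Fourier restriction for algebraic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\ge2$ and $1\le p<2(n+1)/(n+3)$, we prove the scale-invariant $L^p$ restriction estimate with affine surface measure for all real algebraic hypersurfaces in $\R^n$. The constant depends on the hypersurface only through its degree, and no convexity is assumed. The main step is an almost sharp Bernstein inequality for functions with semialgebraic spectrum, obtained from decoupling and polynomial partitioning in phase space.
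\end{abstract}

\section{Introduction}

\subsection{Background}
The Stein--Tomas theorem restricts Fourier transforms to compact hypersurfaces with nonzero Gaussian curvature. The affine restriction problem asks whether the same estimates hold, with a uniform constant, when the curvature may vanish and area is replaced by affine surface measure. Sj\"olin \cite{Sj} settled this for convex plane curves and showed that oscillation must be excluded. The standard way to exclude it is to bound the degree, and for polynomial curves the problem was solved by Stovall \cite{St1}.

For hypersurfaces the question goes back to Kenig, Ponce and Vega \cite{KPV}. In $\R^3$, estimates are known for homogeneous and mixed homogeneous graphs \cite{CKZ,Pa}. In higher dimensions, there are results for certain rotationally symmetric hypersurfaces \cite{St2}, and Oberlin \cite{Ob2} treats $p\le4/3$ under multiplicity hypotheses. The recent work \cite{OA,Ch} on the restriction conjecture concerns positively curved surfaces.

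Uniform decoupling offers another approach. Yang \cite{Y} decoupled all polynomial curves in the plane into pieces adapted to the individual curve. Li and Yang extended this to $\R^3$ and $\R^4$ in \cite{LY1,LY2}, and conjectured that it holds in all dimensions. From the result in $\R^3$, Li \cite{Li} deduced the $L^2$ affine restriction estimate for smooth surfaces with an $\eps$ loss.

Our result differs from these in two respects. It covers every algebraic hypersurface in every dimension, and it holds on the scaling line with no loss.

\subsection{Motivation}
Two natural arguments fail. The $TT^*$ argument needs the measure, damped by the square root of the curvature, to have Fourier decay $|x|^{-(n-1)/2}$. For the graph of $(|\xi|^2-1)^2$ the decay is only $|x|^{-n/4}$; see also \cite{CDMM} for convex examples. The decoupling argument needs an $\ell^2$ inequality, whereas hypersurfaces with curvatures of both signs only satisfy an $\ell^q$ inequality \cite{BD}.

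However, the $\ell^q$ inequality is as good as the $\ell^2$ one if all pieces carry the same mass. We will see that this can be arranged when the data is the indicator function of a semialgebraic set times a phase. Our main task is to show that such data are almost extremal.

\subsection{The main theorem}
A semialgebraic set has \emph{complexity} at most $D$ if it is defined by sign conditions on at most $D$ polynomials of degree at most $D$. The complexity of a map is that of its graph. Throughout, $n\ge2$ and
$$
\theta=\frac2{n+1},\qquad p_n=\frac{2(n+1)}{n+3},\qquad q_n=p_n'=\frac{2(n+1)}{n-1}.
$$

\begin{defn}[Affine surface measure]
Let $\Gamma\sub\R^n$ be semialgebraic of dimension $n-1$. On its smooth part let $\kappa$ be the absolute value of the Gaussian curvature and $\mathcal H$ the area. We put $d\mu=d\mu_\Gamma=\kappa^{1/(n+1)}d\mathcal H$.
\end{defn}

An affine map with Jacobian $J$ multiplies $\mu$ by $J^{1-\theta}$. Hence a uniform $L^p\to L^r(\mu)$ estimate forces $r=(1-\theta)p'$.

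\begin{thm}\label{main}
Let $1\le p<p_n$ and $r=\frac{n-1}{n+1}p'$. There is a constant $C=C(n,D,p)$ such that for every semialgebraic hypersurface $\Gamma\sub\R^n$ of complexity at most $D$,
$$
\norm{\hat g}_{L^r(\mu_\Gamma)}\le C\norm g_{L^p(\R^n)}.
$$
In particular, for every real polynomial $\phi$ of degree at most $D$,
$$
\Big(\int_{\R^{n-1}}|\hat g(\xi,\phi(\xi))|^r\,|\det D^2\phi(\xi)|^{\frac1{n+1}}d\xi\Big)^{1/r}\le C\norm g_p.
$$
\end{thm}

\subsection{Functions with semialgebraic spectrum}
Theorem \ref{main} will be deduced from the following inequality, which does not mention curvature.

\begin{thm}[Bernstein inequality]\label{bern}
Let $S$ be a semialgebraic subset of a parallelepiped $R_0\sub\R^n$, of complexity at most $D$. Suppose that every parallelepiped contained in $S$ has volume at most $v$. If $\hat f$ is supported in $S$, $2\le q\le q_n$ and $\eps>0$, then
$$
\norm f_q\le C_{n,D,\eps}\,(1+|R_0|/v)^\eps\, v^{\frac12-\frac1q}\norm f_2.
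$$
\end{thm}

{\it Remark.}
\begin{enumerate}
\item The power of $v$ is optimal, as a bump function on an inscribed parallelepiped shows. So is the range of $q$: take $\hat f=1_S$ for a thin spherical shell $S$.
\item At $p=p_n$ we only prove a local estimate with an $\eps$ loss (Proposition \ref{local}). We do not prove the lossless estimate at that exponent.
\end{enumerate}

{\it Outline of the paper.} In Section \ref{secmain} we prove Theorem \ref{main} assuming Theorem \ref{bern}. Section \ref{secdec} treats bounded data by decoupling. Section \ref{seciso} contains the symplectic geometry that we need, and Section \ref{secres} contains a rescaling lemma for wave packets. In Section \ref{secboot} we prove a bootstrap inequality and Theorem \ref{bern}.

{\it Notation.} We write $e(z)=e^{2\pi iz}$, and $N_\delta(Z)$ for the $\delta$-neighbourhood of $Z$. A set or map is \emph{tame} if it is semialgebraic of bounded complexity. Implicit constants may depend on these bounds and on parameters such as $\eps$. We use the following standard facts; see \cite{BCR,YC}.
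\begin{enumerate}
\item[(F1)] Projections, choice functions, smooth cell decompositions and triangulations preserve tameness. A tame set has $O(1)$ components, and lies in a tame algebraic set of the same dimension.
\item[(F2)] A tame map $F$ from $\Omega\sub\R^k$ to $\R^k$ satisfies $\int_\Omega|\det DF|\lesssim|F(\Omega)|$. Hence a tame $k$-dimensional subset of the unit ball has $k$-volume $O(1)$.
\item[(F3)] Up to a tame set of smaller dimension, a tame $k$-dimensional set is a union of $O(1)$ \emph{graphs}. By this we mean, after a permutation of coordinates, sets $\{(s,F(s)):s\in\Omega\}$ with $\Omega\sub\R^k$ open, $F$ smooth and tame, and $|DF|\lesssim1$.
\item[(F4)] If $Z\sub\R^k$ is tame of dimension less than $k$, then $N_\delta(Z)$ meets any ball of radius $\Lambda\ge\delta$ in measure $O(\delta\Lambda^{k-1})$.
\end{enumerate}

\section{Proof of the main theorem}\label{secmain}
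In this section we assume Theorem \ref{bern}. The passage from local to global estimates is in the spirit of Tao's $\eps$-removal \cite{Tao}, but we must separate boxes of different shapes as well as different positions.

\subsection{Properties of affine surface measure}
We discard the set where $\kappa=0$. Let $\mathbf n$ be a unit normal, put $\nu=\kappa^{-1/(n+1)}\mathbf n$, and write $\mu_A$ for the restriction of $\mu$ to $A$. By (F2) for the Gauss map, $\int\kappa\,d\mathcal H\lesssim1$. So H\"older's inequality gives
\begin{equation}\label{area}
\mu(A)\lesssim\mathcal H(A)^{n/(n+1)}.
\end{equation}

\begin{lem}\label{aff}
Let $\Gamma$ be tame.
\begin{enumerate}
\item[(a)] $\mu(K)\lesssim|K|^{1-\theta}$ for every convex set $K$.
\item[(b)] $\mu\{\xi:\nu(\xi)\in K\}\lesssim|K|$ for every symmetric convex set $K$.
\item[(c)] For $h\ge0$,
$$\iint\prod_{i=1}^nh(x-\xi_i)\,|\det(\nu(\xi_1),\dots,\nu(\xi_n))|\,d\mu^n(\xi)\,dx\lesssim\norm h_1^n.$$
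\item[(d)] If $A\sub\Gamma$ is tame and bounded, then
$$|\hat\mu_A(x)|\lesssim\sup_t\mu\{\xi\in A:|x\cdot\xi-t|\le1\}.$$
\end{enumerate}
\end{lem}
\begin{proof}
For (a), use affine invariance and \eqref{area}. For (b), apply (F2) to $(t,\xi)\mapsto t\nu(\xi)$, $0<t<1$, whose Jacobian is $t^{n-1}\kappa^{1/(n+1)}$. For (c), which follows Oberlin \cite{Ob1}, apply the bounded multiplicity in (F2) to $(x,\xi_1,\dots,\xi_n)\mapsto(x-\xi_i)_i$. Its Jacobian is $|\det(\mathbf n(\xi_i))|$, and $\nu\,d\mu=\mathbf n\,d\mathcal H$.

Part (d) is the stationary set method of \cite{BGZZ}. The function $m(t)=\mu\{\xi\in A:t\le x\cdot\xi\le t+\frac12\}$ lies in a family definable in the o-minimal structure $\R_{\rm an,exp}$ by \cite{CLR}. So it has $O(1)$ intervals of monotonicity, and $|\hat\mu_A(x)|\sim|\int e(-t)m(t)dt|\lesssim\sup m$.
\end{proof}

By (a) and (d), if a tame set $A\sub\Gamma$ lies in a ball of radius $\Lambda$, then
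\begin{equation}\label{decay}
|\hat\mu_A(x)|\lesssim(\Lambda^{n-1}/|x|)^{1-\theta}.
\end{equation}

\subsection{A local estimate at the endpoint}
\begin{prop}\label{local}
Let $\Gamma$ be tame, $\Lambda\ge2$, and let $U$ be a union of at most $\Lambda$ balls of radius $\Lambda$. Then
$$
\int_U|\hat g|^2d\mu\lesssim_\eps\Lambda^\eps\norm g_{p_n}^2+\Lambda^{-1}\norm g_1^2.
$$
\end{prop}
\begin{proof}
We may assume that $\Gamma$ is a graph over $\Omega\sub\R^{n-1}$. Let $\sigma=\Lambda^{-C}$ with $C$ large. Let $\Omega'$ be the part of $\Omega$ where $\sigma<\kappa<\sigma^{-1}$, and let $\Omega''$ consist of the points at distance more than $\sigma$ from the complement of $\Omega'$.

The part of $\Gamma\cap U$ not lying over $\Omega''$ has $\mu$-measure $O(\Lambda^{-1})$. Indeed, where $\kappa\le\sigma$ this follows from the area bound in (F2). The rest has area $O(\sigma\Lambda^{n-1})$, by $\int\kappa\,d\mathcal H\lesssim1$ and (F4), and we use \eqref{area}.

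Since $|\Omega'|\lesssim\sigma^{-1}$, the set $\Omega''$ is covered by $O(\sigma^{-n})$ balls of radius $\sigma$ inside $\Omega'$. So the graph over each of its $O(1)$ components has diameter $O(\sigma^{-n})$. At a cost of $O(\log\Lambda)$, it therefore suffices to treat a tame set $A\sub\Gamma$ of diameter $\Lambda^{O(1)}$ on which $\kappa\sim h$, where $\sigma\le h\le\sigma^{-1}$.

By \eqref{decay} there is $X=\Lambda^{O(1)}$ with $|\hat\mu_A(x)|\le\Lambda^{-2}$ for $|x|\ge X$. Split $g=\sum g_Q$ over cubes of side $X$. Then
$$\int_A|\hat g|^2d\mu\lesssim\sum_Q\int_A|\hat g_Q|^2d\mu+\Lambda^{-2}\norm g_1^2.$$
As $p_n\le2$, we may assume that $g$ is supported in $[-X,X]^n$. Write $g(x)=\beta(x_n/X)g'(x)$, where $\beta\ge1$ on $[-1,1]$ and $\hat\beta$ is smooth and supported in $[-1,1]$. Put $S=\{\xi+te_n:\xi\in A,\ |t|\le1/X\}$. By Cauchy--Schwarz,
$$
\int_A|\hat g|^2d\mu\lesssim Xh^{\frac1{n+1}}\int_S|\hat g'|^2 .
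$$
If $R\sub S$ is a parallelepiped, Lemma \ref{aff}(a) gives
$$
|R|\lesssim h^{-\frac1{n+1}}\int_{|t|\le1/X}\mu(R-te_n)\,dt\lesssim(Xh^{\frac1{n+1}})^{-1}|R|^{1-\theta}.
$$
So the dual form of Theorem \ref{bern} applies with $v^\theta\sim(Xh^{1/(n+1)})^{-1}$, and gives the result.
\end{proof}

\subsection{The set of large values}
By interpolation with the trivial case $p=1$, it suffices to prove a restricted weak type estimate for each $r\in(2,5/2]$, with $p'=r/(1-\theta)<8$. The Marcinkiewicz theorem applies because $p<r$. Let $B$ be the least constant such that
$$
\lambda^r\mu\{|\hat g|\ge\lambda\}\le B|E|^{r/p}\qquad\text{whenever }|g|\le1_E,\ \lambda>0 .
$$
By exhaustion we may assume that $\Gamma$ is a compact tame subset of a smooth hypersurface with nonzero curvature. Then $B<\infty$ by Stein--Tomas, and we must bound $B$.

The constant $B$ is affine invariant. So fix $g,E,\lambda$ with $|E|=1$ and $\lambda\le1$, and put $M=2+B+\lambda^{-1}$. For the rest of this section, $C$ denotes exponents depending only on $n,D,r$.

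By duality, $|\{|\hat\mu_A|>t\}|\lesssim(B^{1/r}\mu(A)^{1/r'}/t)^{p'}$ for any measurable $A$. Hence
\begin{equation}\label{upper}
\norm{\hat\mu_A}_8+\norm{\hat\mu_A}_\infty\le M^C\qquad\text{if }\mu(A)\le M^C.
\end{equation}
If $|\hat g|\ge\lambda$ on $A$ and $k$ is an even integer, then
\begin{equation}\label{lower}
\norm{\hat\mu_A}_k\ge\lambda\mu(A).
\end{equation}
Indeed, $\lambda\mu(A)\le\norm g_{k'}\norm{\widehat{a\mu_A}}_k$ for a unimodular function $a$, and removing $a$ does not decrease an even norm.

\begin{lem}\label{inverse}
Suppose that $\mu(\Omega)=1$ and $|\hat g|\ge\lambda$ on $\Omega$. Then there is an ellipsoid $R$ of volume $1$ with $\mu(\Omega\cap R)\ge M^{-C}$.
\end{lem}
\begin{proof}
For $n+1$ vectors, let $\Delta$ denote the largest absolute value of the determinant of $n$ of them. If $\Delta>0$, Cramer's rule puts one of the vectors in the symmetric parallelepiped spanned by the others, which has volume $2^n\Delta$.

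\emph{The normals.} Let $h$ be the $8$-fold convolution of $\mu_\Omega$. Then $\norm h_1=1$, and $\norm h_\infty\le M^C$ by \eqref{upper}. Put $\Phi(\xi_0,\dots,\xi_n)=\int\prod_ih(x-\xi_i)\,dx\le M^C$. Jensen's inequality and \eqref{lower} give
$$
\int\Phi\,d\mu_\Omega^{n+1}=\int(\mu_\Omega*h)^{n+1}\ge\norm{\hat\mu_\Omega}_{18}^{18n}\ge M^{-C}.
$$
On the other hand, Lemma \ref{aff}(c) gives
$$\int\Phi\,\Delta(\nu(\xi_0),\dots,\nu(\xi_n))\,d\mu_\Omega^{n+1}\le M^C.$$
Thus $\Delta\le M^C$ on a set of measure at least $M^{-C}$, while $\Delta>0$ almost everywhere by Lemma \ref{aff}(b). So there is a symmetric parallelepiped $K_0$ with $|K_0|\le M^C$ such that the tame set $A=\{\nu\in K_0\}$ satisfies
$$
\mu(\Omega')\ge M^{-C}\ \text{ for }\Omega'=\Omega\cap A,\qquad\mu(A)\le M^C.
$$

\emph{The frequencies.} By Plancherel, positivity and \eqref{lower},
$$\int|\hat\mu_{\Omega'}|^2|\hat\mu_A|^8\ge\norm{\hat\mu_{\Omega'}}_{10}^{10}\ge M^{-C}.$$
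With \eqref{upper}, this gives a set $G$ with $M^{-C}\le|G|\le M^C$ on which both $|\hat\mu_{\Omega'}|$ and $|\hat\mu_A|$ are at least $M^{-C}$.

Let $\varrho$ be the image of $\mu_A\times\mu_A$ under $(\xi,\xi')\mapsto\xi-\xi'$. By Lemma \ref{aff}(d), $\varrho\{\zeta:|x\cdot\zeta|\le2\}\ge M^{-C}$ for $x\in G$. Therefore
$$
\int|\{x\in G:|x\cdot\zeta_i|\le2\text{ for }0\le i\le n\}|\,d\varrho^{n+1}(\zeta)\ge M^{-C}.
$$
By Lemma \ref{aff}(a), the tuples with $\Delta(\zeta_0,\dots,\zeta_n)\le t$ have measure at most $M^Ct^{1-\theta}$. So we can choose a tuple with $\Delta\ge M^{-C}$ for which the integrand is at least $M^{-C}$. This gives a symmetric parallelepiped $K$ with $M^{-C}\le|G\cap K|\le|K|\le M^C$. If $K^*$ is its polar, then
$$
M^{-C}\le\int_K|\hat\mu_{\Omega'}|^2\lesssim|K|\sup_\xi\mu(\Omega'\cap(\xi+K^*)).
$$
Finally, $K^*$ is covered by $M^C$ ellipsoids of volume $1$.
\end{proof}

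\subsection{End of the proof}
The set $\Omega_0=\{|\hat g|\ge\lambda\}$ has measure at most $M^C$. Applying Lemma \ref{inverse} repeatedly, we find disjoint sets $\Omega_1,\dots,\Omega_N\sub\Omega_0$ of a common measure $m=M^{-C}$, with $N\le M^C$ and $\mu(\Omega_0)\le1+Nm$. Each $\Omega_i$ lies in an ellipsoid $R_i$, which is a translate of the image of a fixed ball under some $T_i\in SL_n(\R)$.

Tile $\R^n$ by translates of $T_i^{-\mathsf T}[0,1]^n$. Let $E_i$ be the union of the at most $M^{C_1}$ tiles that meet $E$ in measure at least $M^{-C_1}$. Suppose that $|g'|\le1_{E\setminus E_i}$. Normalizing $T_i$ to be the identity and using \eqref{decay}, we have for any $X\ge1$
$$
\int_{R_i}|\hat g'|^2d\mu\le\iint|g'(x)||g'(y)||\hat\mu_{R_i}(x-y)|\,dx\,dy\lesssim X^nM^{-C_1}+X^{-(1-\theta)}.
$$
We fix $C_1$ so large that the left side is always at most $\lambda^2m/4$.

Let $d(i,j)=\log\max(\norm{T_i^{-1}T_j},\norm{T_j^{-1}T_i})$. Tiles of types $i$ and $j$ meet in measure $O(e^{-d(i,j)/n})$. So for a large constant $C_2$, the inequality $d(i,j)>d_0:=C_2\log M$ implies $|E_i\cap E_j|\le N^{-2}$.

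We now form clusters by the usual ball-growing procedure. Fix an integer $k$. Pick a remaining index. For some $0\le l\le k$, the ball of radius $(l+1)d_0$ around it contains at most $N^{1/k}$ times as many remaining indices as the ball of radius $ld_0$. Declare the remaining indices in the smaller ball a cluster, delete the larger ball, and repeat. The clusters are $d_0$-separated, have radius at most $kd_0$, and contain at least $N^{1-1/k}$ indices altogether.

For a cluster $I$, put $E_I=E\cap\bigcup_{i\in I}E_i$. Then $\sum_I|E_I|\le2$, and $\int_{\Omega_i}|\widehat{g1_{E_I}}|^2d\mu\ge\lambda^2m/4$ for $i\in I$. After a unimodular change of variables, Proposition \ref{local} applies to $\bigcup_{i\in I}R_i$ with $\Lambda=M^{Ck}$. Summing over $I$, we get
$$
\lambda^2mN^{1-1/k}\lesssim\Lambda^\eps\sum_I|E_I|\lesssim M^{Ck\eps}.
$$
Choose $k$ large and then $\eps$ small. Then $\lambda^2\mu(\Omega_0)\lesssim M^{r-2}$, so $\lambda^r\mu(\Omega_0)\lesssim(3+B)^{1/2}$. Hence $B\lesssim1$, which proves Theorem \ref{main}.

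\section{Decoupling and bounded data}\label{secdec}
The next proposition implies Theorem \ref{bern} when $|\hat f|$ is the indicator function of a tame set.

\begin{prop}\label{bounded}
Let $A$ be a tame subset of a simplex $\Delta\sub\R^n$ that contains no parallelepiped of volume greater than $v$. If $|F|\le1_A$, then
$$
\norm{\hat F}_{q_n}\lesssim_\eps(1+|\Delta|/v)^\eps v^{\theta/2}|A|^{1/2}.
$$
\end{prop}

Our input is the theorem of Bourgain and Demeter \cite{BD}. Suppose that the $F_\tau$ are supported in the $O(K^{-2})$-neighbourhoods of the $K^{-1}$-caps of a fixed nondegenerate quadratic graph in $\R^{k+1}$. Then for $2\le q\le2(k+2)/k$,
\begin{equation}\label{BD}
\Big\lVert\sum_\tau\hat F_\tau\Big\rVert_q\lesssim_\eps K^{k(\frac12-\frac1q)+\eps}\Big(\sum_\tau\norm{\hat F_\tau}_q^q\Big)^{1/q}.
\end{equation}
By Fubini this also holds for cylinders. We extend it by the iteration of Pramanik and Seeger \cite{PS}.

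\begin{lem}\label{rank}
Let $j\le n-1$, let $\phi$ be $C^5$ near $0\in\R^j$ with Hessian of constant rank $k$, and let $\eps>0$. For every sufficiently small cube $V$ centred at $0$ and every small $\delta$, the vertical $\delta$-neighbourhood of the graph over $V$ has a partition into $O(\delta^{-k/2})$ sets $\tau$ with the following properties.
\begin{enumerate}
\item[(a)] Each $\tau$ lies in a convex polytope with $O_n(1)$ faces and volume $O(\delta)$. This polytope is covered by $O(\delta^{-(j-k)/2})$ balls of radius $O(\delta^{1/2})$ centred on the graph over $V$.
\item[(b)] If $F_\tau$ is supported in $\tau\times\R^{n-j-1}$, then
$$\Big\lVert\sum_\tau\hat F_\tau\Big\rVert_{q_n}\lesssim\delta^{-\frac k4-\eps}\max_\tau\norm{\hat F_\tau}_{q_n}.$$
\end{enumerate}
The implicit constants may depend on $\phi$, $V$ and $\eps$.
\end{lem}
\begin{proof}
The case $k=0$ is trivial. Otherwise let $y(\xi)\in\R^k$ consist of $k$ components of $\nabla\phi$ with independent differentials. Near $0$, both $\nabla\phi$ and $\phi-\xi\cdot\nabla\phi$ are functions of $y$. So the tangent plane at $\xi$ is the graph of an affine function $\ell(\cdot,y(\xi))$, and $\nabla_y\ell(\xi,y(\xi))=0$. Differentiating this identity shows that $Q=D_y^2\ell(0,y(0))$ is nondegenerate.

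Let $V$ have side $\eps_0$. Consider the points $(\xi,t)$ of the neighbourhood for which $y(\xi)$ lies in a cube with centre $y_0$ and side $\sigma\lesssim\eps_0$. Put $z=(y_0-y(\xi))/\sigma$. If $\sigma^2\ge\delta/\eps_0$, Taylor's formula gives
$$
\sigma^{-1}\nabla_y\ell(\xi,y_0)=Qz+O(\eps_0),\qquad\sigma^{-2}(t-\ell(\xi,y_0))=-\tfrac12Qz\cdot z+O(\eps_0).
$$
The left sides are independent affine functions of $(\xi,t)$. So \eqref{BD}, with an integer $K\sim\eps_0^{-1/2}$, decouples this cube into cubes of side $\sigma/K$. For small $\eps_0$ the implicit constant in \eqref{BD} is at most $K^\eps$. Iterating until $\sigma\sim\delta^{1/2}$ proves (b).

For (a), take the polytope over $V$ on which the two left sides are bounded. At its points $|y(\xi)-y_0|\lesssim\sigma$ and $|t-\phi(\xi)|\lesssim\sigma^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bounded}]
Let $\eps<\theta/2$, and consider the ratio $\norm{\hat F}_{q_n}|A|^{-1/2}|\Delta|^{-\eps}$. We claim that if $|\Delta|/v$ is large enough, there are a simplex $\Delta'\sub\Delta$ with $|\Delta'|\le|\Delta|/2$ and a restriction $F'$ of $F$ to a subset of $\Delta'$ such that the ratio for $(F',A\cap\Delta',\Delta')$ is no smaller.

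The sets $A\cap\Delta'$ have uniformly bounded complexity, so the claim can be iterated until $|\Delta|\lesssim v$. At that point Hausdorff--Young bounds the ratio by $|\Delta|^{\theta/2-\eps}\lesssim v^{\theta/2-\eps}$, as required.

Suppose that the claim fails. By affine invariance, it fails for a sequence $(F_i,A_i)$ in a fixed simplex $\Delta$ with $v_i\to0$. Let $m_i$ be normalized Lebesgue measure on $A_i$. Then $F_i\ne0$, and for every $\Delta'$ and $F'$ as above,
\begin{equation}\label{fail}
\norm{\hat F'}_{q_n}\lesssim m_i(\Delta')^{1/2}|\Delta'|^\eps\norm{\hat F_i}_{q_n}.
\end{equation}
Along a nonprincipal ultrafilter, let $Z$ be the Hausdorff limit of the $\bar A_i$, and let $m$ be the setwise limit of the $m_i$. For a coordinate projection $\Pi:\R^n\to\R^{j+1}$, put
$$
m_\Pi^*(\xi)=\sup_{t>0}t^{-j}\,m(\Pi^{-1}B(\xi,t)).
$$
Volumes in semialgebraic families are definable in $\R_{\rm an,exp}$ \cite{CLR}, and limits of definable families are definable \cite{vdD}. So $Z$ and $m^*_\Pi$ are definable. The set $A_i$ lies within $O(v_i^{1/n})$ of its boundary, so $\dim Z<n$ by (F4). By the Vitali covering lemma, $\{m_\Pi^*=\infty\}$ has zero $j$-dimensional Hausdorff measure, and so has dimension less than $j$.

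Cell decomposition now gives compact sets $Z=Z_{n-1}\supseteq\dots\supseteq Z_0\supseteq Z_{-1}=\varnothing$ as follows. Near each point of $Z_j\setminus Z_{j-1}$, some $\Pi$ maps $Z_j$ into the graph of a $C^5$ function on $\R^j$ with Hessian of constant rank, and $m_\Pi^*$ is bounded on this graph.

We cover $Z_0,Z_1,\dots$ in turn by open sets. Suppose that a neighbourhood of $Z_{j-1}$ has been covered. The rest of $Z_j$ is compact, so it is covered by the preimages under projections $\Pi$ of finitely many graphs as in Lemma \ref{rank}, which we apply with $\eps/2$. Fix these graphs, and thicken them by a small $\delta$.

Consider one of them, of rank $k$. By Lemma \ref{rank}(a), the cylinder over each polytope has $m$-measure $O(\delta^{k/2})$, and meets $\Delta$ in $O(1)$ simplices of volume $O(\delta)$. Let $G$ be any restriction of $F_i$ to a subset of the thickened cylinder. For $i$ in a member of the ultrafilter, \eqref{fail} and Lemma \ref{rank}(b) give
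$$
\norm{\hat G}_{q_n}\lesssim\delta^{-\frac k4-\frac\eps2}\delta^{\frac k4}\delta^\eps\norm{\hat F_i}_{q_n}.
$$
Choose $\delta$ so small that the total contribution at this stage is at most $\norm{\hat F_i}_{q_n}/(2n)$. After $n$ stages we have covered a neighbourhood of $Z$, and hence $A_i$ for some admissible $i$. This gives $\norm{\hat F_i}_{q_n}\le\frac12\norm{\hat F_i}_{q_n}$, a contradiction.
\end{proof}

\section{Isotropic sets}\label{seciso}
From now on, \emph{exponents denoted by $c$ are positive and depend only on the dimension and on $\eps\in(0,1)$, not on complexity.} In this section all sets and maps are tame and bounded, and $\delta$ is sufficiently small. We write $\omega=d\eta\wedge du$ for the symplectic form on any $\R^{2m}$.

By (F2), tame functions $F,G$ on a planar set satisfy
\begin{equation}\label{wedge}
\int|dF\wedge dG|\lesssim\norm F_\infty\norm G_\infty.
\end{equation}

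\begin{defn}[Reductions]
Let $Z\sub\R^{2m}$. A map $\pi:Z\to\R^{2m'}$ is a \emph{$\delta$-reduction} if every tame map $\iota$ from a planar set into $Z$ satisfies
$$\int|\iota^*\omega-(\pi\circ\iota)^*\omega|\lesssim\delta.$$
The constant may depend on the complexity of $\iota$. We say $Z$ is \emph{$\delta$-isotropic} if the map to $\R^0$ is a $\delta$-reduction.
\end{defn}

Compositions and products of $\delta$-reductions are $\delta$-reductions. If $Z$ is $\delta$-isotropic, then so are $N_\delta(Z)$ and the image of $Z$ under a $\delta$-reduction. To see this, lift $\iota$ by a choice function and use \eqref{wedge}.

The following elementary lemma is in the spirit of \cite{YC}.

\begin{lem}\label{cubes}
Let $G$ be a graph over $\Omega\sub\R^k$ with $k\ge1$, and let $B\sub\Omega$ satisfy $|B|\lesssim\sigma$. Fix $l$ and $O(1)$ bounded tame functions $h$ on $\Omega$. Then there are $O(\sigma^{-2k})$ cubes $Q$ of side $\sigma^2$ and a tame set $W\sub\bar G$ of dimension less than $k$ such that:
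\begin{enumerate}
\item[(a)] $3Q\sub\Omega\setminus B$, and $|D^jh|\lesssim\sigma^{-j}$ on $3Q$ for $j\le l$;
\item[(b)] every point of $G$ lies over one of the cubes or within $O(\sigma^{1/k})$ of $W$.
\end{enumerate}
\end{lem}
\begin{proof}
A tame function has $O(1)$ intervals of monotonicity on each line. So the integral of $|D^{j+1}h|$ over the set where $|D^jh|\le\sigma^{-j}$ is $O(\sigma^{-j})$. By Chebyshev's inequality and induction, we may enlarge $B$ so that each $h$ is smooth and satisfies the required bounds off $B$.

Take all cubes of a grid with $3Q\sub\Omega\setminus B$, and let $W$ be the part of $\bar G$ over $\partial B\cup\partial\Omega$. Any other point of $\Omega$ is joined to $\partial B\cup\partial\Omega$ by a segment in $\Omega$ of length $O(\sigma^{1/k})$. Lift this segment to $G$.
\end{proof}

\begin{lem}\label{dim}
A $\delta$-isotropic set in $\R^{2m}$, $m\ge1$, lies within $O(\delta^{1/2m})$ of a tame $\delta$-isotropic set of dimension at most $m$.
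\end{lem}
\begin{proof}
Consider a $\delta$-isotropic graph over $\Omega\sub\R^k$ with $k>m$. Every constant $k$-form on $\R^{2m}$ is divisible by $\omega$. Applying this to the volume form of $\R^k$ and slicing by level sets of $k-2$ coordinates, we get $|\Omega|\lesssim\delta$. Now use Lemma \ref{cubes} with $B=\Omega$, and descend in dimension.
\end{proof}

\begin{defn}[Efficient covers]
An \emph{$(\eps,\delta)$-cover} of a set consists of $O(1)$ scales $\delta'\in[\delta,\delta^c]$ and, for each such scale, $O(\delta'^{-\eps})$ tame sets, all of which together cover it.
\end{defn}

\begin{lem}\label{wall}
If $W\sub\R^{2m}$ has dimension less than $2m$, then $N_\delta(W)$ has an $(\eps,\delta)$-cover in which each set of scale $\delta'$ admits a $\delta'$-reduction to $\R^{2m-2}$.
\end{lem}
\begin{proof}
We induct on $k=\dim W$. A $\delta$-ball is $\delta$-isotropic, which settles $k=0$. By (F3) we may assume that $W$ is the graph of some $F$. Apply Lemma \ref{cubes} to the entries of $DF$, with $\sigma=\delta^{\eps/4m}$ and $l$ so large that $\sigma^l\le\delta$. The part near the lower-dimensional set is covered by the induction hypothesis, at scale $O(\sigma^{1/k})$.

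It remains to find a $\delta$-reduction over each doubled cube. Translate, and permute the coordinates symplectically. Then the piece lies in a ball of radius $O(\sigma^2)$ about $0$, and on it
$$\eta_m=P(u,\eta')+O(\delta),\qquad\eta'=(\eta_1,\dots,\eta_{m-1}).$$
Here $P$ is a Taylor polynomial of degree $l$ of a component of $F$, and $\sigma^{-1}P(\sigma\,\cdot)$ has bounded coefficients.

Write $u=(u',u_m)$. Let $\pi_0(u,\eta')\in\R^{2m-2}$ be obtained by following the Hamiltonian flow of $-P$, with time variable $u_m$, back to time $0$. Then
$$\pi_0^*\omega=d\eta'\wedge du'+dP\wedge du_m,$$
and rescaling by $\sigma$ shows that $|D^j\pi_0|\lesssim\sigma^{1-j}$ near the piece. Let $\pi$ be the Taylor polynomial of $\pi_0$ of degree $l$. On the piece, $\omega-\pi^*\omega$ equals $d(\eta_m-P)\wedge du_m$ plus a form with coefficients $O(\delta)$. So $\pi$ is a $\delta$-reduction by \eqref{wedge}.
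\end{proof}

\begin{defn}[Plates]
Let $0\le k\le n$ and $\delta\le\ell\le1$. Let $F:\R^k\to\R^{n-k}$ and $\psi:\R^k\to\R$ be polynomials with bounded degrees and coefficients. Up to a permutation of coordinates, put
$$\gamma(s,w)=u_0+(\ell s,\ \ell F(s)+\delta w).$$
The associated \emph{$\delta$-plate} consists of the points $(\gamma(s,w),\eta)\in\R^{2n}$ with $|s|,|w|,|\eta|\lesssim1$ and
$$|D\gamma(s,w)^{\mathsf T}\eta-\ell\,\nabla_{s,w}\psi(s)|\lesssim\delta.$$
\end{defn}

\begin{lem}\label{plates}
A $\delta$-isotropic set $Z\sub\R^{2n}$ has an $(\eps,\delta)$-cover in which each set of scale $\delta'$ is a $\delta'$-plate.
\end{lem}
\begin{proof}
We prove this by induction on $k$, for sets whose $u$-coordinate lies within $\delta$ of a tame $k$-dimensional set. The case $k=0$ is immediate, and the case $k=n$ is the lemma.

We may assume that the $k$-dimensional set is the graph of $F$ over $\Omega$. Write $u=(s,w)$ and $\eta=(\eta',\eta'')$ accordingly. On the part of $Z$ where $s\in\Omega$ and $|w-F(s)|\lesssim\delta$, put
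$$\pi(u,\eta)=(s,\ \eta'+DF(s)^{\mathsf T}\eta'').$$
Then $\omega-\pi^*\omega=d\eta''\wedge d(w-F)$, so $\pi$ is a $\delta$-reduction. By Lemma \ref{dim}, its image is within $O(\delta')$ of a $\delta$-isotropic set of dimension at most $k$, where $\delta'=\delta^{1/2n}$.

Off a lower-dimensional subset of $\R^k$, that set is a union of $O(1)$ sets $\{(s,A(s))\}$, with $A$ smooth and bounded on an open cell. View $A$ as a one-form. Slicing by coordinate planes gives $\int|dA|\lesssim\delta$.

Let $\sigma=\delta'^{\eps/2n}$ and $\ell=\sigma^2$. Let $B$ consist of the lower-dimensional set, the cell boundaries, and the set where some $|dA|>\delta/\sigma$. Apply Lemma \ref{cubes} to $DF$ and the maps $A$, extended by zero, with $l$ large. The part of $Z$ near the resulting set $W$ is covered by induction.

On each cube, replace $F$ and $A$ by Taylor polynomials, which changes them by $O(\delta)$ in $C^1$. The radial primitive $\psi$ of the polynomial replacing $A$ satisfies $|\nabla\psi-A|\lesssim\delta/\sigma$. Each point of $Z$ over the doubled cube therefore satisfies, for one of the maps $A$,
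$$|w-F(s)|\lesssim\delta',\qquad|\eta'+DF^{\mathsf T}\eta''-\nabla\psi|\lesssim\delta'/\sigma\le\delta'/\ell.$$
After the cube is rescaled to unit size, this describes a $\delta'$-plate. There are $O(\sigma^{-2k})=O(\delta'^{-\eps})$ of them.
\end{proof}

\section{Wave packets and rescaling}\label{secres}
Let $X$ be large, and put $L=X^\eps$ and $\delta_0=L^{-1/2}$. A quantity is \emph{negligible} if it is $O_N(X^{-N})$ for all $N$.

Fix a real $\chi\in C_c^\infty((-1,1)^n)$ with $\sum_{k\in\Z^n}\chi(\cdot-k)^2=1$. For $L^2\le\Lambda\le X^2$ put $\rho=L/\Lambda$. The functions
$$
\varphi_{y,\eta}(u)=(2\rho)^{-n/2}\chi\Big(\frac{u-y}\rho\Big)e(\Lambda\eta\cdot u),\qquad(y,\eta)\in\rho\Z^n\times(2L)^{-1}\Z^n,
$$
form a Parseval frame of $L^2(\R^n)$.

\begin{defn}[Charts and arrays]
A \emph{chart} is a unitary operator $U$ of the form
$$(Uh)(\gamma(u))=J^{-1/2}e(\psi(u))h(u).$$
Here $\psi$ is a real polynomial, $\gamma$ is a polynomial automorphism with constant Jacobian $J=X^{O(1)}$, and both have bounded degree. An \emph{array} at frequency $\Lambda$ is a sequence $a=(a_{y,\eta})$ supported where $|y|,|\eta|\lesssim1$. In the chart $U$ it represents the function $U\sum a_{y,\eta}\varphi_{y,\eta}$, and we put
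$$
\norm a_*=(J\rho^n)^{1/2}\sum_y\max_\eta|a_{y,\eta}|.
$$
\end{defn}

The norm $\norm a_*$ is a substitute for the $L^1$ norm which does not increase when entries are deleted. Note that $\norm a_2\le X^{O(1)}\norm a_*$.

\begin{lem}[Rescaling]\label{rescale}
Let $\Lambda\ge L^3$ and $\delta_0\le\delta\le\delta'\le1$. Suppose that $a$ is supported in a $\delta$-plate. Then the function represented by $a$ is represented in a new chart by an array $a'$ at frequency $\Lambda'=\delta'\Lambda$, up to an $L^2$ error which is negligible relative to $\norm a_2$. Moreover $\norm{a'}_2\le\norm a_2$, and $\norm{a'}_*\lesssim\norm a_*$ if $\delta'=\delta$.
\end{lem}
\begin{proof}
Let $\gamma,\psi,\ell$ be the data of the plate. Let $U_0$ be the chart given by $\gamma$ and the phase $\Lambda\ell\psi$, and let $J_0$ be its Jacobian. The new chart is $UU_0$. Expand $U_0^{-1}\sum a_{y,\eta}\varphi_{y,\eta}$ in the frame $\varphi'$ at frequency $\Lambda'$, which has $\rho'=\rho/\delta'$.

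The function $U_0^{-1}\varphi_{y,\eta}$ has bounded support, an amplitude that is smooth at scale $\rho$, and phase $\Lambda(\eta\cdot\gamma-\ell\psi)$. On its support the gradient of this phase is $O(\Lambda\delta+L)=O(\Lambda')$, and the higher derivatives are $O(\Lambda)=O(\rho^{-2})$. Since $\rho\Lambda'\ge L^{1/2}$, integration by parts shows that the new coefficients with $|\eta'|$ larger than a constant are negligible and rapidly decreasing. We discard them. The $\ell^2$ bound follows from the frame property.

Now let $\delta'=\delta$ and $|\eta'|\lesssim1$. We have $|D^j\gamma^{-1}|\lesssim\delta^{-1}\ell^{1-j}$. So the amplitude of $U_0\varphi'_{y',\eta'}$ is smooth at scale $\delta\rho'=\rho$, and its phase has $j$-th derivatives $O(\Lambda\ell^{1-j})$. These are $O(\rho^{-j})$ for $j\ge2$, because $\Lambda\ell\ge L^2$. Consequently, for each $y$,
$$
\sum_\eta|\langle\varphi_{y,\eta},U_0\varphi'_{y',\eta'}\rangle|\lesssim\rho^{n/2}(J_0\rho'^n)^{-1/2}.
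$$
For each $y$, the left side vanishes for all but $O(1)$ values of $y'$. Summing gives $\norm{a'}_*\lesssim\norm a_*$.
\end{proof}

Fix a polynomial $P\ge0$ of bounded degree, and put $w=e^{-P}$. A \emph{state} at frequency $\Lambda$ consists of two charts and two arrays $a,b$, representing functions $f,g$. Its \emph{ratio} is
$$
\mathcal Q=\frac{|\int w f\hat g\,|}{\norm a_2\,\norm b_*^\theta\,\norm b_2^{1-\theta}}.
$$
The next lemma says that the bilinear form only sees an isotropic set of pairs of packets.

\begin{lem}\label{relation}
For any two charts $U_1,U_2$ and any $\Lambda\ge L^3$, there is a tame $\delta_0$-isotropic set $\mathcal L\sub\R^{2n}\times\R^{2n}$ with the following property. For bounded indices with $(y,\eta,z,\zeta)\notin\mathcal L$, the integral $\int w\,U_1\varphi_{y,\eta}\,\widehat{U_2\varphi_{z,\zeta}}$ is negligible.
\end{lem}
\begin{proof}
We first prove a nonstationary phase estimate which is uniform in the size of the phase. Let $\Theta$ be a complex polynomial of bounded degree on $\C^N$, and let $B$ be the real unit ball. Suppose that $\operatorname{Re}\Theta\le0$ on $B$, $\operatorname{Re}\Theta\le-A$ on $\partial B$, and $|\nabla\Theta|\ge A$ on the complex ball of radius $3$. We claim that
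\begin{equation}\label{contour}
\Big|\int_Be^\Theta\Big|\lesssim e^{-A}.
\end{equation}
The unit speed gradient flow of $-\operatorname{Re}\Theta$, run for time $1$, moves $B$ into $Y=\{|z|\le2,\ \operatorname{Re}\Theta\le-A\}$ and keeps $\partial B$ inside $Y$. So $\partial B$ is a boundary in $Y$. Triangulate the pair $(Y,\partial B)$ by $O(1)$ tame simplices. Only $O(1)$ complexes can occur, so $\partial B$ bounds a simplicial chain in $Y$ with bounded coefficients. By (F2) this chain has bounded volume. Since $e^\Theta dz$ is exact on $\C^N$, Stokes' theorem gives \eqref{contour}.

In the two charts the kernel of the bilinear form is $X^{O(1)}e(\Psi)$, where $\Psi$ is a polynomial on $\C^{2n}$ of bounded degree with $\operatorname{Im}\Psi\ge0$ on $\R^{2n}$. Let $\mathcal L$ be the set of bounded $(y,\eta,z,\zeta)$ for which some $p\in\C^{2n}$ satisfies
$$
|p-(y,z)|\le\delta_0,\qquad|\Lambda^{-1}\nabla\Psi(p)+(\eta,\zeta)|\le\delta_0.
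$$
Choose $p$ as a tame function. Since $\sum_jd(\partial_j\Psi(p))\wedge dp_j=0$, \eqref{wedge} shows that $\mathcal L$ is $\delta_0$-isotropic.

Off $\mathcal L$, rescale by $\rho$. The integral becomes $X^{O(1)}\int e(\Phi)\chi_1$, with a fixed bump function $\chi_1$. Here $\operatorname{Im}\Phi\ge0$ at real points, and $|\nabla\Phi|\ge K:=L^{1/2}$ on any complex ball of bounded radius.

Let $A=K/10$, and insert $1=(A/\pi)^n\int e^{-A|u-u_0|^2}du_0$. Up to negligible errors, we may assume that $u_0$ is bounded and $|u-u_0|\le1$. We may also replace $\chi_1$ by the part of its Fourier integral with frequencies $|\sigma|\le K/2$. Now apply \eqref{contour}, centred at $u_0$, to
$$\Theta(u)=2\pi i(\Phi(u)+\sigma\cdot u)-A\sum_j(u_j-u_{0,j})^2.\qedhere$$
\end{proof}

\section{Proof of the Bernstein inequality}\label{secboot}
We lower the frequency step by step, until both functions are essentially single chirps on curved boxes. The picture of curved boxes in phase space is Fefferman's \cite{Fe}. The reason that no power is lost is a count: if $\R^{2m}$ is cut into $N$ cells by a polynomial, then an $m$-dimensional variety meets only $O(N^{1/2})$ of them.

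We use two facts about tame algebraic sets in $\R^N$. A \emph{cell} of a polynomial is a component of the complement of its zero set.
\begin{enumerate}
\item[(P1)] Given finitely many weighted varieties of dimension at most $k$, and $d\ge1$, there is a nonzero polynomial of degree at most $d$ each of whose cells meets an $O(d^{k-N})$ fraction of the weight. This is due to Guth and Katz \cite{GK} for points and to Guth \cite{Gu} in general. Weights are reduced to counting by repeating varieties, with an extra point added to each copy.
\item[(P2)] A variety of dimension at most $k$ meets $O(d^k)$ cells of a polynomial of degree $d$; see \cite{BB}.
\end{enumerate}
The implicit constants do not depend on $d$.

\subsection{The bootstrap inequality}
\begin{prop}\label{boot}
For every state at frequency $\Lambda\ge L^3$ there are $\delta\in[\delta_0,\delta_0^c]$ and a state at frequency $\delta\Lambda$ whose ratios satisfy
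$$
\mathcal Q\lesssim\delta^{-C_n\eps}\mathcal Q'+\text{negligible}.
$$
\end{prop}
\begin{proof}
We repeatedly delete entries of $a$ and $b$. At each stage their supports lie in tame sets $Z_1,Z_2$, which carry $\delta$-reductions $\pi_i:Z_i\to\R^{2m_i}$. Initially $\delta=\delta_0$, $m_1=m_2=n$, and the $\pi_i$ are the identity. We omit negligible errors.

\emph{Partitioning.} Suppose that $m_1+m_2>0$, and put $\bar\delta=\delta^{1/5n}$. The set $(\pi_1\times\pi_2)(\mathcal L\cap(Z_1\times Z_2))$ is $\delta$-isotropic. By Lemma \ref{dim}, it lies within $\bar\delta$ of a tame variety $Y$ of dimension at most $m_1+m_2$. Each fibre $\{z\}\times\R^n$ is isotropic. So in the same way, $\pi_2(Z_2\cap(\{z\}\times\R^n))$ lies within $\bar\delta$ of a tame variety $Y_z$ of dimension at most $m_2$.

Let $d$ be large. Using (P1) and taking products, choose polynomials $P_i$ on $\R^{2m_i}$ of degree $O(d)$ as follows. Each cell of $P_1$ contains the images under $\pi_1$ of an $O(d^{-2m_1})$ fraction of the support of $a$, both by cardinality and with weights $|a|^2$. The polynomial $P_2$ does the same for $b$. In addition, each cell of $P_2$ meets an $O(d^{-m_2})$ fraction of the $Y_z$, weighted by $\max_\zeta|b_{z,\zeta}|$. If $m_i=0$ we take $P_i=1$.

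Call an index a \emph{wall index} if its image is within $\bar\delta$ of the zero set of $P_i$. Split the other indices by cells, obtaining arrays $a_O$ and $b_{O'}$. If $b_{O'}$ has a nonzero entry over $z$, then $Y_z$ meets $O'$. Hence
$$
\norm{a_O}_2\lesssim d^{-m_1}\norm a_2,\qquad\norm{b_{O'}}_2\lesssim d^{-m_2}\norm b_2,\qquad\norm{b_{O'}}_*\lesssim d^{-m_2}\norm b_*.
$$
By Lemma \ref{relation}, $a_O$ and $b_{O'}$ interact only if $Y$ meets $O\times O'$. By (P2) there are $O(d^{m_1+m_2})$ such pairs, so the powers of $d$ cancel. Thus, losing a factor $C$ in the ratio which is \emph{independent of $d$}, we can do one of two things. Either we pass to a pair $(a_O,b_{O'})$, or we pass to arrays one of which contains only wall indices.

In the first case we repeat the argument, with the same $Z_i$, $\pi_i$ and $d$. Each time, the support of one array shrinks by a factor of at least $d$. So the second case occurs after $O_n(\log X/\log d)$ repetitions. By choosing $d$ large in terms of the current complexity, we can make the accumulated loss smaller than any prescribed power of $X$.

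In the second case, apply Lemma \ref{wall} to a bounded part of the zero set of $P_i$, with an exponent $\eps'$ to be chosen. Keep the indices that map into the set of the cover with the largest contribution. If this set has scale $\delta'$, we lose $O(\delta'^{-\eps'})$ in the ratio. Composing its reduction with $\pi_i$ lowers $m_i$ by one, and we continue with $\delta'$ in place of $\delta$.

\emph{Passing to plates.} After $2n$ rounds we have $m_1=m_2=0$, so both supports lie in $\delta$-isotropic sets. Apply Lemma \ref{plates}, and restrict $a$ to one $\delta_1$-plate. Apply it again at scale $\delta_1$, and restrict $b$ to one $\delta_2$-plate, with $\delta_2\ge\delta_1$. Lemma \ref{rescale}, with $\delta'=\delta_2$ for both arrays, now gives a state at frequency $\delta_2\Lambda$.

\emph{Choice of exponents.} We have used $2n+2$ covers. The $t$-th has an exponent $\eps_t$. It replaces the current scale $\delta$ by some $\delta'\le\delta^{c_t}$ at a cost $O(\delta'^{-\eps_t})$, where $c_t$ depends only on $n$ and $\eps_t$. Choose the exponents in reverse order, by $\eps_t=\eps\prod_{s>t}c_s$. Then each cover costs $O(\delta_2^{-\eps})$, and $\delta_2\le\delta_0^c$ with $c=\prod_tc_t$. Finally, in each round choose $d$ so that the loss from the cells is at most $\delta_0^{-c\eps}\le\delta_2^{-\eps}$.
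\end{proof}

\subsection{Proof of Theorem \ref{bern}}
By interpolation with $q=2$ it suffices to treat $q=q_n$. We may assume that $R_0=[-1,1]^n$ and, by Hausdorff--Young, that $v$ is small. Let $X=v^{-C_0}$, where $C_0=C_0(n,D)$ is large. It suffices to prove
\begin{equation}\label{goal}
\norm{\hat g}_{L^2(S)}\lesssim X^{C_n\eps}v^{\theta/2}\norm g_1^\theta\norm g_2^{1-\theta}.
\end{equation}
Indeed, this gives the weak $L^{q_n}$ bound for $f$ by duality. Together with the bounds in $L^2$ and $L^\infty$, it gives the strong bound with a further logarithmic loss.

\emph{Reduction to a weight $w$.} Let $S$ be defined by sign conditions on nonzero polynomials $P_i$. We normalize the largest coefficient of each to have modulus $1$, and include the functions $1\pm\xi_j$ among them. The part of $R_0$ where some $|P_i|\le X^{-1/10}$ has measure at most $v$, and is handled by Hausdorff--Young.

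The rest of $S$ is covered by $(\log X)^{O(1)}$ sets which meet $S$ and have the form
$$\{|P_i/t_i-1|\le1/\log X\text{ for all }i\},\qquad X^{-1/10}\le|t_i|\lesssim1.$$
For one such set, put $P=(\log X)^2\sum_i(P_i/t_i-1)^2$ and $w=e^{-P}$. Then $w\gtrsim1$ on that set, and $w\le e^{-(\log X)^2}$ off $S$. Also $|D^jw(\xi)|\lesssim_{j,N}X^{j/2}(1+|\xi|)^{-N}$. So it suffices to bound $\norm{w\hat g}_2$.

The Fourier transform of $w^2$ is negligible and rapidly decreasing outside $B(0,X)$. Splitting $g$ over cubes of side $X$ and summing by H\"older's inequality, we may assume that $g$ is supported in $[-X,X]^n$. We must then bound $\int wf\hat g$ for $f\in L^2(R_0)$.

Expand $f$ in the identity chart and $g$ in the chart $\gamma(u)=Xu$, at frequency $\Lambda=X^2$. The coefficients $a,b$ satisfy
$$\norm a_2=\norm f_2,\qquad\norm b_2=\norm g_2,\qquad\norm b_*\lesssim\norm g_1.$$
In these charts the kernel is $X^{n/2}w(\xi)e(-X\xi\cdot u)$. So packets with $|\eta|>1$ contribute negligibly, by integration by parts. It remains to bound the ratio of the resulting state.

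\emph{Iteration.} Apply Proposition \ref{boot} until $L^2\le\Lambda<L^3$. Each step divides $\Lambda$ by at least $\delta_0^{-c}$, and $c$ does not depend on complexity. So there are $O_{n,\eps}(1)$ steps, and all degrees, complexities and implicit constants remain bounded. The product of the scales $\delta$ is at least $X^{-2}$. Hence the total loss is $O(X^{C_n\eps})$.

\emph{The final state.} Let $f,g$ now denote the functions of the final state, and $J_1,J_2$ the Jacobians of its charts. The arrays have $O(L^{3n})$ entries, and $\rho\ge L^{-2}$. So $f$ is supported in a tame set $A_0$ of measure $O(J_1)$, namely the image of a cube under the first chart, and
$$|f|\lesssim L^{3n}J_1^{-1/2}\norm a_2.$$
Since $1/p_n-1/2=\theta/2$, we also have
$$
\norm g_{p_n}\lesssim L^{3n}(J_2\rho^n)^{\theta/2}\max|b|\le L^{3n}\norm b_*^\theta\norm b_2^{1-\theta}.
$$
The part of $\int wf\hat g$ outside $S$ is negligible. For the rest, apply Proposition \ref{bounded} to $A=A_0\cap S$. This gives
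$$\norm{\widehat{1_Swf}}_{q_n}\lesssim X^\eps L^{3n}v^{\theta/2}\norm a_2.$$
By H\"older's inequality the final ratio is $O(X^{C_n\eps}v^{\theta/2})$. This proves \eqref{goal}, and completes the proofs of Theorems \ref{bern} and \ref{main}.

\end{document}
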